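\documentclass[10pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathbb{E}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Prb{\mathbb{P}}
\newcommand\cP{{\mathcal P}}
\newcommand\cA{{\mathcal A}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cK{{\mathcal K}}
\newcommand\nto{\not\to}
\newcommand\eps{\epsilon}
\newcommand\Lm[1]{Lemma~\ref{l:#1}}
\newcommand\Th[1]{Theorem~\ref{t:#1}}

\begin{document}

\title{No Percolation at Criticality in the Secrecy Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the secrecy graph, the nodes and the eavesdroppers of a wireless network form independent
Poisson processes, and each node sends an edge to every node that is nearer to it than all
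the eavesdroppers. Sarkar and Haenggi distinguished five types of percolation in this graph,
each with a critical density of eavesdroppers. We prove that, for all five types and in
every dimension $d\ge2$, there is no percolation at the critical density and the phase
transition is continuous. The recent proofs of the corresponding result for Bernoulli
percolation do not apply, since the edges here are both directed and dependent. Our main tool
is a new gluing inequality which allows for both features.
\end{abstract}

\section{Introduction}

A wireless link can be made secure when the intended receiver is closer to the transmitter
than any eavesdropper. The {\em secrecy graph} of Haenggi~\cite{Hae} consists of the links
with this property. Pinto and Win~\cite{PW} showed that it has a phase transition, and Sarkar
and Haenggi~\cite{SH} gave bounds on five percolation thresholds, corresponding to five
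meanings of ``component'' in a directed graph. These results do not say how the network fails.
Does the proportion of nodes able to broadcast over arbitrary distances shrink to zero as
eavesdroppers are added, or does it collapse from a positive value?

For Bernoulli percolation on $\Z^d$, this question was settled in all dimensions only in 2026.
Kozma and Nitzan~\cite{KN} had reduced it to the {\em gluing inequality}
\begin{equation}\label{kn}
\Prb(o\leftrightarrow t)\ge\Prb(o\leftrightarrow A)\min_{a\in A}\Prb(a\leftrightarrow t),
\end{equation}
which was proved in~\cite{Led,OAI}; see~\cite{Jor} for an exposition and~\cite{JLS} for the
random-cluster model. Feng~\cite{Fen} has since obtained a polynomial rate, and Wu and
Yang~\cite{WY} have given a different proof for $d\ge3$. For dependent models in the plane
there is a general criterion of Baldasso~\cite{Bal}.

All of this work concerns undirected connections, and \eqref{kn} is false for directed graphs,
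even with independent edges. For example, for $i=1,2$, let $\vec{oa_i}$ and $\vec{a_it}$ be open
with probability $3/4$, and let $\vec{a_io}$ always be open. The two sides of \eqref{kn} are
then $828/1024$ and $855/1024$. The secrecy graph presents a second difficulty: one
eavesdropper affects many edges, so two clusters can influence each other without being joined.

In this paper we prove a gluing inequality of a different form for the secrecy graph, and
deduce that all five transitions are continuous.

\section{Model}

Fix $d\ge2$. The {\em black points} $\cP$ and the {\em red points} $\cP'$ are independent Poisson
processes in $\R^d$ with intensities $1$ and $\lambda>0$. In $\vec G_{\rm sec}$, there is an edge
from $x\in\cP$ to $y\in\cP$ when the open ball $B(x,\|x-y\|)$ is {\em red-free}, that is, disjoint
from $\cP'$. Two points are adjacent in $G_{\rm sec}$ if there is an edge in at least one
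direction between them, and in $G'_{\rm sec}$ if there are edges in both.

We write $\cG$ for any one of four directed graphs: $\vec G_{\rm sec}$, its reverse, and
$G_{\rm sec}$ and $G'_{\rm sec}$ with their edges directed both ways. In each case an edge from
$x$ to $y$ is present because one or both of $B(x,\|x-y\|)$ and $B(y,\|x-y\|)$ is red-free. We
call these red-free balls the {\em witnesses} of the edge. The same rule defines edges between
arbitrary locations $x,y\in\R^d$. Connection events are increasing in $\cP$ and decreasing in
$\cP'$, so Harris's inequality applies to them. For this, the Mecke formula and other standard
facts about Poisson processes, see~\cite{LP}.

The unit cubes of the integer grid will be called {\em tiles}. We write $X\to Y$ if there is
a path in $\cG$, possibly of length zero, from a black point of $X$ to a black point in a tile
meeting $Y$. We write $X\to\infty$ if infinitely many points can be reached from $X$. The
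words ``in $\Omega$'' mean that the path exists when every location outside $\Omega$ is declared red
and the black points there are removed. A {\em boundary condition} for a bounded open set $\Omega$
consists of a closed red set and a finite black set, both outside $\Omega$, and a subset $S$ of
these black points, the {\em sources}. Inside $\Omega$ the two processes are Poisson as before.

We will often use the following fact.
\begin{itemize}
\item[(F)] If a ball has diameter at least $10ds$, and $x$ is in its closure, then the ball contains
a cube of the grid $s\Z^d$ lying wholly within distance $10ds$ of $x$.
\end{itemize}

\section{Percolation}

We use the notation of~\cite{SH}, which follows~\cite{BB}. The events ${\bf O},{\bf I},{\bf U}$ and
${\bf B}$ say that infinitely many points can be reached from some black point, for the four
choices of $\cG$ in the order listed above. The event ${\bf S}$ says that $\vec G_{\rm sec}$ has an
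infinite strongly connected subgraph. Each of these events ${\bf X}$ has probability
$p_{\bf X}(\lambda,d)\in\{0,1\}$, non-increasing in $\lambda$, and its threshold is
$\lambda_{{\bf X},d}=\sup\{\lambda:p_{\bf X}(\lambda,d)=1\}$. Let $\theta_{{\bf X},d}(\lambda)$ be the
probability that a black point added at the origin has an infinite component of type ${\bf X}$.
It is positive exactly when $p_{\bf X}(\lambda,d)=1$.

\begin{theorem}\label{t:main}
Let $d\ge2$ and ${\bf X}\in\{{\bf U},{\bf O},{\bf I},{\bf S},{\bf B}\}$.
\begin{itemize}
\item[(i)] The set of $\lambda>0$ with $p_{\bf X}(\lambda,d)=1$ is open. Thus there is no
${\bf X}$-percolation at $\lambda_{{\bf X},d}$. Moreover, $\theta_{{\bf X},d}$ is continuous at
$\lambda_{{\bf X},d}$.
\item[(ii)] For every $\lambda$, critical or not,
$p_{\bf O}(\lambda,d)=p_{\bf I}(\lambda,d)=p_{\bf S}(\lambda,d)$.
\item[(iii)] If ${\bf X}\ne{\bf S}$, then $\theta_{{\bf X},d}$ is continuous on $(0,\infty)$, and
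whenever it is positive there is ${\bf X}$-percolation in some slab $\R^2\times(-M,M)^{d-2}$.
\end{itemize}
\end{theorem}

The main step is \Th{glue}. Roughly, it says that sources which are very likely to reach many
tiles, each with a fair chance of leading to a target, are very likely to reach the target.
To prove it, we explore the set of points reachable from the sources, conditioned to miss the
target, and follow a potential which measures the cost of avoiding the tiles that are still
promising. Given the red points, the model is an independent site percolation, and a correlation
inequality controls the effect of revealing black points. Red points will be revealed only at
moments when their effect can be charged to that of nearby black points.

\subsection{A correlation inequality (\cite{BHK},~\cite{BK})}

Let the vertices of a finite directed graph be open independently, with arbitrary probabilities.
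Write $u(S,R)$ for the probability that there is no directed path of open vertices from $S$ to $R$.
The next lemma is a variant of inequalities of van den Berg and Kahn~\cite{BK} and of van den
Berg, H\"aggstr\"om and Kahn~\cite{BHK}, and the method of proof is theirs.

\begin{lemma}\label{l:corr}
For all sets of vertices $S_1,S_2,R_1,R_2$,
\[
u(S_1,R_1)\,u(S_2,R_2)\le u(S_1\cap S_2,R_1\cup R_2)\,u(S_1\cup S_2,R_1\cap R_2).
\]
In particular, when the probabilities are positive, $-\log u(S,R)$ is submodular in $R$, and
$\log(u(S,R)/u(S',R))$ is non-decreasing in $R$ whenever $S\subset S'$.
\end{lemma}
\begin{proof}
If $S_1\cap S_2=\emptyset$, replace both $R_i$ on the left by $R_1\cap R_2$ and use Harris's
inequality. Otherwise take $z\in S_1\cap S_2$, and let $f_x(S,R)$ be the value of $u(S,R)$ given
that $z$ is in state $x\in\{0,1\}$. For $z\in S$, this can be computed in the graph with $z$
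deleted: if $x=1$, we add the out-neighbours of $z$ to $S$ and multiply by the indicator of
$z\notin R$. Induction on the number of vertices, and monotonicity in $S$, give
\[
f_x(S_1,R_1)f_y(S_2,R_2)\le f_{x\wedge y}(S_1\cap S_2,R_1\cup R_2)f_{x\vee y}(S_1\cup S_2,R_1\cap R_2).
\]
The four functions theorem~\cite{AD} on $\{0,1\}$ says that the same inequality then holds for the
four means. For the last two assertions, take $S_1=S_2$, or take $S_1\subset S_2$ and
$R_1\subset R_2$.
\end{proof}

The lemma remains true if some of the open vertices form a Poisson process in a bounded region,
with edges given by a fixed measurable rule. To see this, take as vertices a Poisson process of
intensity $n$, and open each with probability $1/n$. Two such thinnings of the same process are
within $O(1/n)$ of being independent in total variation. Hence the conditional probability of
any event, given the vertices, converges in $L^2$ to its Poisson probability.

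\subsection{The exploration}

We need a large even integer $\ell$ and a small $\sigma>0$. They depend only on $d$ and $\lambda$,
and are fixed, in this order, in \Lm{key}. Put $r=10d\ell$ and $m=100r$. Until the end of
Section~\ref{s:glue}, positive constants $c$ and $C$ may depend on $d,\lambda,\ell$ and $\sigma$,
while $C_0$ does not depend on $\ell$ or $\sigma$. All three may change from line to line.

A {\em cube} is a cube of the grid $\ell\Z^d$. We divide each tile into congruent cubical {\em cells}
of diameter at most $\sigma/100$. The {\em blocks} are the translates of $[0,2m3^{d+1}]^d$ by the
vectors with coordinates
\[
2m\Big(3^{d+1}n_i+\sum_{j>i}3^jn_j\Big),\qquad 1\le i\le d,\quad n\in\Z^d.
\]
They tile space like bricks in a wall. Two blocks either share a $(d-1)$-dimensional piece of
boundary, made of faces of cubes, or are at distance at least $2m$. In the first case we say that
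they {\em touch}.

Fix $\Omega$ and a boundary condition. Let $\Omega_0$ be the union of the blocks inside $\Omega$,
and reveal both colours in $\Omega\setminus\Omega_0$. We generate the black points of $\Omega_0$ as
follows. Call a location in $\Omega_0$ {\em admissible} if it is at distance at least $\sigma$ from
all red points of $\Omega_0$. The {\em ordinary} black points are the admissible points of an
independent unit Poisson process. Also, each red point $x\in\Omega_0$ carries a {\em cloud}, an
independent unit Poisson process in $B(x,\sigma)$. A point of this cloud is black if it lies in
$\Omega_0$ and $x$ is its nearest red point in $\Omega_0$. This gives the correct distribution. The
{\em environment} $\xi$ consists of the red points and their clouds, and is independent from
cube to cube.

A cube is {\em empty} if it has no red point. It is {\em crowded} if one of its red points has a
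non-empty cloud, or is within $10\sigma$ of another of its red points or of its boundary. A block
is {\em regular} if none of its cubes is empty or crowded, and every block touching it lies in
$\Omega_0$. At first all blocks of $\Omega_0$ are {\em hidden}. To {\em uncover} a block, we reveal
its environment and, if it is irregular, uncover every hidden block touching it. We begin by
uncovering all blocks of $\Omega_0$ that touch a block outside $\Omega_0$, and write $\cF_0$ for
the information obtained so far. From now on,
\begin{equation}\label{belt}
\text{every block at distance less than $2m$ from a hidden block is hidden or regular.}
\end{equation}

To {\em scan} a set is to reveal the ordinary points in it. The {\em found} points are the known
black points which can be reached from $S$ through known black points. A location is {\em active}
if it is admissible and unscanned, and receives an edge from a found point. A cell is {\em near} if
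its distance from some hidden block is less than $m$. Let $n_0$ bound the number of cells within
distance $r+1$ of a cell, and let $\eta$ be the volume of a cell divided by $4(n_0+2)$. A
{\em trigger} is a near cell whose active part has volume at least $\eta$.

At each step we apply the first of the following rules that is available, and we stop when none is.
\begin{enumerate}
\item Choose a trigger uniformly at random, scan its active part, and uncover all hidden blocks at
distance less than $m$ from it.
\item Scan the active part of a cell which contains a found point and has positive active volume.
\item Scan the active part of any cell with positive active volume.
\end{enumerate}
Choices in rules 2 and 3 are made in a fixed order. Write $\cF_t$ for the history after $t$ steps.

\begin{lemma}\label{l:inv}
At all times, the following hold.
\begin{itemize}
\item[(a)] Found points are at distance at least $m-2r$ from the hidden blocks. The edges at these
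points are determined by the history. Active and scanned locations are at distance at least $m-3r$
from the hidden blocks.
\item[(b)] At most a quarter of each near cell has been scanned.
\end{itemize}
Almost surely the exploration stops, having found all the points reachable from $S$.
\end{lemma}
\begin{proof}
We use induction on time. By \eqref{belt} and (F), a ball containing no revealed red point has
diameter less than $r$ if its closure has a point at distance between $2r$ and $m+2r$ from the
hidden blocks. So the first assertion of (a) implies the others.

Black points that are known but not ordinary are at distance at least $2m-1$ from the hidden blocks.
Ordinary points found by rule~1 are at distance at least $m$ when the step ends. Suppose that a found
point $x$ is at distance less than $m-1$. The red points around $x$ are $10\sigma$-separated, so there
is a wholly admissible cell inside $B(x,\sigma)$. Admissible locations there at distance less than
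$\sigma$ are joined both ways, so by (b) this cell is a trigger. Hence there is no such $x$ when rule
2 or 3 is used, and these rules only scan locations at distance at least $m-1-r$. This proves (a).

A cell $q$ which is still near has been scanned only by rules 2 and 3, each time in volume less than
$\eta$. Within distance $r+1$ of $q$, a found point sends edges to all admissible locations in its
own cell. So rule 2 has been applied to $q$ at most once. Between two applications of rule 3 to $q$,
a new point must be found within distance $r$ of $q$. Its cell had no found point at the first
application, as otherwise that cell would already have been fully scanned. So $q$ has been scanned
at most $n_0+2$ times, which gives (b).

The last assertion holds because there are finitely many cells and black points.
\end{proof}

\subsection{Local modifications (\cite{AG})}

We now compare the effect of uncovering blocks with the effect of scanning a trigger, in the spirit
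of Aizenman and Grimmett~\cite{AG}. Nothing that has been revealed may be modified. Also, a large
red-free region is not rare enough to pay for arbitrary changes throughout its volume, so most of
our changes will be confined to thin tubes.

Add to $\cG$ two {\em sinks} for each tile. They receive edges from all black points in the tile, and
send none. The {\em hard} sink is always open, and the {\em soft} sink is open with probability $1/2$,
independently of everything else. The soft sinks are never revealed. For a finite set $R$ of sinks,
$S\to R$ means that an open sink of $R$ can be reached from $S$.

Fix a time, and condition on the history. Let $\Delta$ be the active part of a cell; we also use
$\Delta$ to name the cell. Given the whole environment $\xi$, let $u^\xi(R)$ be the probability that
$S\nto R$. Let $u^\xi_\Delta(R;\chi)$ be this probability given also that $\chi$ is the set of ordinary
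points in $\Delta$, and let $u^\xi_\Delta(R)=u^\xi_\Delta(R;\emptyset)$. Define
\[
\alpha^\xi(R;\chi)=1-\frac{u^\xi_\Delta(R;\chi)}{u^\xi_\Delta(R)},\qquad
s^\xi_\Delta(R)=\E_\chi\big[\alpha^\xi(R;\chi)^2\big].
\]
Here and below, $0/0$ is read as $1$. Since $\Prb(\chi\ne\emptyset)\le1/4$, we have
\begin{equation}\label{small}
\tfrac34u^\xi_\Delta\le u^\xi\le u^\xi_\Delta,\qqu\!\!\!\!\qquad(\E_\chi\alpha^\xi)^2\le\tfrac14s^\xi_\Delta .
\end{equation}

Suppose now that $\Delta$ is a trigger. Let $\xi'$ be an independent copy of $\xi$ on the hidden blocks.
Let $\cK$ be the smallest set of blocks which contains the hidden blocks at distance less than $m$ from
$\Delta$, and has the following property: any hidden block that is irregular in $\xi$ or $\xi'$, and is at
most two steps from $\cK$ in the touching graph of hidden blocks, belongs to $\cK$. Put $k=|\cK|$.

Let $V$ be the union of $\cK$ and the hidden blocks touching it. It contains every block that rule 1 would
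uncover, in either environment. Every block outside $\cK$ which touches $V$ is regular in both. Let $V^+$
be the $2r$-neighbourhood of $V$, and let $W$ be the union of the cubes meeting its $5r$-neighbourhood. By
\Lm{inv}, nothing in $W$ is found, active or scanned.

Let $\zeta$ agree with $\xi'$ in $V$ and with $\xi$ elsewhere. Exchanging $\xi$ and $\xi'$ inside $V$, or
outside $V$, preserves both $\cK$ and the joint distribution. Therefore
\begin{equation}\label{swap}
\begin{split}
&(\xi,\zeta,\cK)\text{ and }(\zeta,\xi,\cK)\text{ have the same distribution, and}\\
&\zeta\text{ is independent of what rule 1 reveals about $\xi$.}
\end{split}
\end{equation}

Consider any environment agreeing with $\xi$ outside $V$. By (F), applied at distance $3r$ from $V$, a
red-free ball whose closure meets $V^+$ has its closure in $W$. Consequently,
\begin{equation}\label{local}
\begin{split}
&\text{an edge with an end outside $W$ has no end in $V^+$,}\\
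&\text{and is unaffected by changing the environment in $V$.}
\end{split}
\end{equation}
When $W$ is used as a source, we include the sinks of its tiles. By following a path from its last visit to
$W$, we see from \eqref{local} that the event $S\cup W\nto R$ depends neither on the environment in $V$ nor
on the ordinary points in $V^+$. Let $u_W(R)$ be its probability given the environment and
$\chi=\emptyset$, and define
\[
\beta^\xi(R)=1-u_W(R)/u^\xi_\Delta(R).
\]
We define $\beta$ for other environments in the same way, keeping $W$ fixed.

\begin{lemma}\label{l:key}
One can choose $\ell$ and $\sigma$ so that, for every history, trigger $\Delta$, finite set of sinks $R$
and $j\in\{0,1\}$,
\[
\E\big[k^2\,u^\xi_\Delta(R)^j\,\beta^\xi(R)^2\big]\le
C\sum_{\Delta'}\E\big[u^\xi_{\Delta'}(R)^j\,s^\xi_{\Delta'}(R)\big],
\]
where the sum is over the triggers within distance $C$ of $\Delta$.
\end{lemma}
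\begin{proof}
We first repair the environment in $V$, then lay a chain of black points from a trigger into $W$, and
finally add up the costs. We omit $R$ from the notation for $u$, $s$ and $\beta$.

\medskip\noindent{\em The repair.}
Let $\Gamma$ be the union of the segments joining the centers of cubes of $V$ with a common face. It has
length at most $C_0\ell k$. Since touching blocks share faces of cubes, each component of $\Gamma$ enters a
block at distance less than $m$ from $\Delta$.

Construct $\tilde\xi$ from $\xi$ in three stages. First, resample each empty or crowded cube of $V$,
conditioned to be neither. Second, delete the red points within distance $1/10$ of $\Gamma$. Third, in
each red-free tile within distance $20d$ of $\Gamma$, add a red point with an empty cloud, uniformly in
the concentric cube of side $1/2$. In $\tilde\xi$, the blocks in or touching $V$ have no empty cubes and
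no cloud points, and their red points are $10\sigma$-separated. By (F), a red-free ball whose closure
comes within distance $1$ of $\Gamma$ has diameter less than $10d$.

Let $n$ be the number of crowded cubes of $\xi$ in $V$. Consider the event that the Poisson process
defining the ordinary points has no point within $20d$ of $\Gamma$, or within $2r$ of one of these $n$
cubes. It depends only on $V^+$, and has probability
\[
p\ge\exp(-C_0\ell k-C_0\ell^dn).
\]
On this event, the graph for $\tilde\xi$ is a subgraph of that for $\xi$. Indeed, a new vertex would be
within $\sigma$ of a deleted red point, and a new edge would have a witness containing one, so the points
involved would lie in the excluded region. Hence
$u^{\tilde\xi}_\Delta-u_W\ge p(u^\xi_\Delta-u_W)$. This implies $\beta^{\tilde\xi}\ge p\beta^\xi$, and so
\begin{equation}\label{repair}
(u^\xi_\Delta)^j(\beta^\xi)^2\le p^{-2}(u^{\tilde\xi}_\Delta)^j(\beta^{\tilde\xi})^2.
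\end{equation}

\noindent{\em The chain.}
In this part the environment is fixed to be $\tilde\xi$. Say that a cell $q\subset W$ is {\em useful} if it
contains a black point with a path to an open sink of $R$, or if it is wholly admissible and its tile has
an open sink in $R$. Every tile in $W$ has a wholly admissible cell. So, writing $\cE_q$ for the event that
$S\nto R$ and $q$ is useful, we have
\begin{equation}\label{union}
u^{\tilde\xi}_\Delta\beta^{\tilde\xi}\le2\sum_{q\subset W}\Prb(\cE_q).
\end{equation}

Fix a cell $q\subset W$ containing an admissible location. We choose a sequence of sets, starting with the
cell $\Delta$, so that any admissible locations in consecutive sets are joined both ways. It has three parts.
\begin{itemize}
\item The first part consists of at most $C$ wholly admissible near cells, leading from $\Delta$ to the
component of $\Gamma$ closest to $q$.
\item The second part consists of at most $C_0\ell k$ balls of radius $1/200$, with centers spaced by at
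most $1/50$ along $\Gamma$.
\item The third part consists of at most $C$ wholly admissible cells within $7r$ of $V$, leading from
$\Gamma$ to $q$. It ends with $q$ if $q$ is wholly admissible, and otherwise with a cell joined to every
admissible location in $q$.
\end{itemize}
In the first and third parts we move straight, in steps shorter than $\sigma$, making detours around the
$10\sigma$-separated red points. If $\Delta$ is at the edge of the $m$-neighbourhood of the block we are
heading for, we start with steps of length $\sigma/2$, almost parallel to this edge but inclined inwards,
and away from the closest red point. This keeps the cells near.

Let $\Delta'$ be the last trigger in the sequence. By \Lm{inv}(a), it is $\Delta$ or lies in the first part.
From each set after $\Delta'$, discard the active and scanned locations. By \Lm{inv}(b), at least half of
each set remains. Call the remaining sets the {\em links}, and let $F$ be their union.

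Let $Z$ be the unscanned region within distance $r$ of the cells of the sequence, or within $20d$ of $\Gamma$.
Its volume is at most $C+C_0\ell k$. No found point sends an edge into $F$, and any other black point which
does so is an ordinary point of $Z$.

Suppose that $\cE_q$ holds. If $q$ is useful because of a path, fix one; none of its points can be reached
from $S$. Delete all points of $Z$ that are not on this path. The resulting configuration belongs to the
following event $\cE'_q$:
\begin{quote}
$S\nto R$, the active part $\Delta'$ contains no point, no point reachable from $S$ sends an edge into $F$,
and $q$ is useful.
\end{quote}
Summing over the possible deleted subsets with the Mecke formula gives $\Prb(\cE_q)\le e^{|Z|}\Prb(\cE'_q)$.

The conjunction of the first three conditions in $\cE'_q$ does not depend on the points in $F$, and the fourth
is increasing in them. By Harris's inequality, the probability $\pi$ that $\cE'_q$ holds and every link
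contains a point satisfies
\[
\pi\ge ce^{-C_0\ell k}\Prb(\cE'_q)\ge ce^{-C_0\ell k}\Prb(\cE_q).
\]
On this last event, adding any point to $\Delta'$ gives $S\to R$. As $\Delta'$ has volume at least $\eta$, it
follows that $s^{\tilde\xi}_{\Delta'}\ge c(\pi/u^{\tilde\xi}_{\Delta'})^2$. There are at most $Ck$ cells in $W$,
so \eqref{small} and \eqref{union} yield
\begin{equation}\label{chain}
(u^{\tilde\xi}_\Delta)^j(\beta^{\tilde\xi})^2\le
Ck^2e^{C_0\ell k}\sum_{\Delta'}(u^{\tilde\xi}_{\Delta'})^js^{\tilde\xi}_{\Delta'}.
\end{equation}

\noindent{\em The cost.}
A {\em pattern} specifies $\cK$, and marks which of its cubes are empty or crowded in $\xi$ and in $\xi'$. There
are at most $C_0^k$ patterns with $k$ blocks, and each has at least $k-C_0$ marks. A cube is empty with
probability $e^{-\lambda\ell^d}$, and crowded with a probability $p_\sigma$ which tends to $0$ with $\sigma$.

Restrict to the event that a given pattern occurs. After the first stage of the repair, the density of the
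resulting measure with respect to the distribution of $\xi$ is at most a product over the marks, with a factor
$2e^{-\lambda\ell^d}$ for each empty cube and $2p_\sigma$ for each crowded one. The second stage empties a region
of volume at most $C_0\ell k$, and the third puts one point in some of $C_0\ell k$ tiles, provided they had none.
Together they multiply the bound on the density by at most $e^{C_0\ell k}$.

By \eqref{repair} and \eqref{chain}, the lemma therefore holds with the constant
\[
C\sum_{k\ge1}k^4e^{C_0\ell k}\gamma^{k-C_0},\qquad\text{where }
\gamma=2\max\{e^{-\lambda\ell^d},\,p_\sigma e^{C_0\ell^d}\}.
\]
Since $d\ge2$, the sum converges if we take $\ell$ large and then $\sigma$ small.
\end{proof}

We also take $\ell$ so large, and $\sigma$ so small, that clusters of blocks irregular in either of two independent
environments, connected by at most two steps at a time, have sizes with an exponential tail.

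\subsection{The gluing inequality}\label{s:glue}

Let $T$ and $\cA$ be finite sets of tiles. They may depend on $\cF_0$, and throughout this section we condition on
$\cF_0$. For a tile $a$, let $E_a$ be the event that every location in $a$ sends an edge to some black point $z$
with $z\to T$. (A set of tiles is reached when a black point in one of them is reached.) Let $N$ be the number of
tiles of $\cA$ reached from $S$.

\begin{theorem}\label{t:glue}
There is a constant $c=c(d,\lambda)>0$ such that, for every $\Omega$ and every boundary condition, if
$\Prb(E_a\mid S\nto T)\ge g$ for all $a\in\cA$, then
\[
\Prb(S\nto T)\le\big(\E\,2^{-N}\big)^{cg^3}.
\]
\end{theorem}
\begin{proof}
Identify $T$ with its hard sinks and $\cA$ with its soft sinks, and let $\Q=\Prb(\cdot\mid S\nto T)$. At time $t$,
for $a\in\cA$ and $R\subset\cA$, define
\[
g(a)=\Q(E_a\mid\cF_t),\qquad H(R)=\E\big[-\log u^\xi(R)\bigm|\cF_t\big].
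\]
Note that the second expectation is under $\Prb$. The function $H$ is non-decreasing, vanishes at $\emptyset$, and
is submodular by \Lm{corr}. Our potential is
\[
\Phi_t=\int_0^13x^2H(\{a\in\cA:g(a)>x\})\,dx .
\]
This is the Lov\'asz extension~\cite{Lov} of $H$, evaluated at $g(\cdot)^3$. For any ordering $a_1,a_2,\dots$ of
$\cA$, with $R_i=\{a_1,\dots,a_i\}$, we have
\begin{equation}\label{greedy}
\Phi_t\ge\sum_i\big(H(R_i)-H(R_{i-1})\big)g(a_i)^3,
\end{equation}
with equality if $g(a_i)$ is non-increasing in $i$. Indeed, by submodularity, the increments belonging to any set
$R$ add up to at most $H(R)$.

By Jensen's inequality, $\Phi_0\ge-g^3\log\E\,2^{-N}$. Always, $0\le\Phi_t\le|\cA|\log2$. When the exploration stops,
$g(a)=0$ for each tile that was reached, and $H$ vanishes on the others, so $\Phi_t=0$. It is therefore enough to
show that the total expected decrease of $\Phi_t$ under $\Q$ is at most $-C\log\Prb(S\nto T)$.

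\medskip\noindent{\em One step.}
Condition on $\cF_t$, and order $\cA$ so that $g_i=g(a_i)$ is non-increasing. For the moment, fix the set $\Delta$
to be scanned. Let $\omega$ be the outcome of the step, consisting of $\chi$ and any uncovered blocks. A star will
denote a value after the step. Put $u=\Prb(S\nto T\mid\cF_t)$ and $\rho=u^*/u$, so that $\rho$ is the density of
$\omega$ under $\Q$ with respect to $\Prb$. Define
\begin{align*}
h_i&=\E\big[-\log u^\xi_\Delta(R_i)+\min\{2,-\log(1-\alpha^\xi(R_i;\chi))\}\bigm|\omega\big],\\
\bar h_i&=\E\big[-\log u^\xi_\Delta(R_i)\big].
\end{align*}
Without the truncation at 2, $h_i$ would equal $H^*(R_i)$. Since $\Delta$ is active, the points of $\chi$ act as
extra sources. So \Lm{corr} shows that $\alpha^\xi(R_i;\chi)$ is non-decreasing in $i$, and hence
\begin{equation}\label{incr}
0\le h_i-h_{i-1}\le H^*(R_i)-H^*(R_{i-1}).
\end{equation}
We have $\min\{2,-\log(1-x)\}\ge x+x^2/2$ on $[0,1]$, and $-\log(1-x)\le x+x^2$ on $[0,1/4]$. Since
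$u^\xi=u^\xi_\Delta(1-\E_\chi\alpha^\xi)$, it follows from \eqref{small} that
\begin{equation}\label{gain}
\E h_i\ge H(R_i)+\tfrac14\gamma_i,\qquad\text{where }\gamma_i=\E\,s^\xi_\Delta(R_i).
\end{equation}

By the convexity of $x^3$,
\[
\rho(g_i^*)^3\ge g_i^3+e_i,\qquad\text{where }e_i=3g_i^2(\rho g_i^*-g_i)-2g_i^3(\rho-1).
\]
Here $\E e_i=0$ and $|e_i|\le5g_i^2J$, where $J$ is the maximum of $|\rho-1|$ and all the $|\rho g^*_i-g_i|$. Put
\[
D_i=\sum_{j\le i}\big|(h_j-h_{j-1})-(\bar h_j-\bar h_{j-1})\big|.
\]
By \eqref{greedy} and \eqref{incr}, $\rho\Phi_{t+1}\ge\sum_i(h_i-h_{i-1})(g_i^3+e_i)$. As $\E e_i=0$, we may subtract
$\bar h_i-\bar h_{i-1}$ from the coefficient of $e_i$ when taking expectations. Summing by parts and using \eqref{gain},
we obtain
\begin{equation}\label{drift}
\E[\rho\Phi_{t+1}]-\Phi_t\ge\int_0^1\Big(\tfrac34x^2\gamma_{i(x)}-10x\,\E[JD_{i(x)}]\Big)dx,
\end{equation}
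where $i(x)$ is the number of indices with $g_i>x$.

\medskip\noindent{\em The error term.}
For rule 1, let $\zeta$, $k$, $W$ and $\beta$ be as in the previous section. For rules 2 and 3, put $\zeta=\xi$, $k=1$,
$W=\emptyset$ and $\beta=0$. In all cases $\zeta$ is distributed as $\xi$ and is independent of $\omega$. We will bound
$D_i$ and $J$ by comparing both $\xi$ and $\zeta$ with the situation in which $W$ is a source.

For $D_i$, write
\[
\log\frac{u^\zeta_\Delta(R_i)}{u^\xi_\Delta(R_i)}=\log\frac{u^\zeta_\Delta(R_i)}{u_W(R_i)}-\log\frac{u^\xi_\Delta(R_i)}{u_W(R_i)}.
\]
By \Lm{corr}, each logarithm on the right is non-decreasing in $i$. Each vanishes at $i=0$, so its total variation up
to $i$ is just its value at $i$. If $W$ has no ordinary points and its soft sinks are closed, then $W\nto R_i$, by
\eqref{local}. So Harris's inequality shows that each logarithm is at most $Ck$. A quantity $-\log(1-\beta)$ which is
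at most $Ck$ is at most $(1+Ck)\beta$. Therefore
\begin{equation}\label{Dbound}
D_i\le C\,\E\big[\alpha^\xi(R_i;\chi)+k\beta^\xi(R_i)+k\beta^\zeta(R_i)\bigm|\omega\big].
\end{equation}
We also need the crude bound
\begin{equation}\label{crude}
D_i\le C\,\E[k\mid\omega]\le Ck.
\end{equation}
For the second inequality, suppose that rule 1 uncovers $k_0$ blocks. Then $k_0\le Ck$. Given $\omega$, the rest of
$\cK$ lies in at most $Ck_0$ subcritical clusters of unexamined blocks, so $\E[k\mid\omega]\le Ck_0$.

For $J$, let $\chi'$ be an independent copy of $\chi$, and put
\begin{align*}
U&=u^\xi_\Delta(T)/u,&X&=\alpha^\xi(T;\chi)+\beta^\xi(T),\\
U'&=u^\zeta_\Delta(T)/u,&X'&=\alpha^\zeta(T;\chi')+\beta^\zeta(T).
\end{align*}
The event $E_a$ is unaffected by adding points which cannot reach $T$. So, given $\xi$, the probability of
$E_a\cap\{S\nto T\}$ with $\chi$ in $\Delta$ differs by at most $uUX$ from the probability of $E_a\cap\{S\cup W\nto T\}$
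with $\Delta$ empty. By \eqref{local}, the latter is the same for $\xi$ and $\zeta$. The same holds with $E_a$ omitted.
Hence
\[
J\le\E[UX+U'X'\mid\omega].
\]
Set $Y=\E[UX^2+U'X'^2\mid\omega]$ and $Y_0=\E[U\beta^\xi(T)^2\mid\omega]$. We have $\E[U'\mid\omega]\le2$ by
\eqref{small}, and $U(1-\beta^\xi(T))=u_W(T)/u\le U'$. By Cauchy--Schwarz,
\[
\E[U\mid\omega]\le2+\sqrt{Y_0\,\E[U\mid\omega]},\qquad\text{so}\qquad\E[U\mid\omega]\le4+Y_0 .
\]
Two more applications of Cauchy--Schwarz give $J^2\le Y(6+Y_0)$, and then
\begin{equation}\label{cs}
\E[JD_i]^2\le\E Y\cdot\big(6\,\E D_i^2+\E[Y_0D_i^2]\big).
\end{equation}

Let $\kappa_t=\E[Us^\xi_\Delta(T)]$. If rule 1 is being used, let all expectations, including those defining $\gamma_i$
and $\kappa_t$, now include the uniform choice of the trigger. Both \eqref{drift} and \eqref{cs} remain valid. Average
\Lm{key} over $\Delta$, noting that each trigger $\Delta'$ appears at most $C$ times. Together with \eqref{swap},
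\eqref{Dbound} and \eqref{crude}, this gives
\[
\E D_i^2\le C\gamma_i,\qquad\E Y\le C\kappa_t,\qquad\E[Y_0D_i^2]\le C\,\E[k^2U\beta^\xi(T)^2]\le C\kappa_t .
\]
The first bound uses $j=0$ and the other two use $j=1$. For rules 2 and 3, all three bounds are immediate. Thus
$\E[JD_i]\le C\sqrt{\kappa_t\gamma_i}+C\kappa_t$. Completing the square in $x\sqrt{\gamma_{i(x)}}$ in \eqref{drift}, we get
\begin{equation}\label{step}
\E_\Q[\Phi_{t+1}\mid\cF_t]\ge\Phi_t-C\kappa_t .
\end{equation}

\noindent{\em Summing over the steps.}
Let $u^\xi_t$ be the value of $u^\xi(T)$ at time $t$. Given $\xi$, $\cF_t$ and $\Delta$, the density of $\chi$ under $\Q$ is
\[
f=\frac{u^\xi_{t+1}}{u^\xi_t}=\frac{1-\alpha^\xi(T;\chi)}{1-\E_\chi\alpha^\xi(T;\chi)}\le\frac43 .
\]
Hence $\E_\chi[f\log f]\ge c\operatorname{Var}_\chi f\ge c\,s^\xi_\Delta(T)$, using \eqref{small}. Given $\cF_t$, the density
of $\xi$ under $\Q$ is $u^\xi_t/u\ge\frac34U$. Consequently
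\[
c\sum_t\E_\Q\kappa_t\le\sum_t\E_\Q\log\frac{u^\xi_{t+1}}{u^\xi_t}\le-\E_\Q\log u^\xi_0\le-\log\Prb(S\nto T),
\]
where the last step is Jensen's inequality for $x\log x$. With \eqref{step}, this proves the theorem.
\end{proof}

\subsection{Steering (\cite{GM},~\cite{KN})}

For the rest of the proof, fix $\lambda$ and suppose that $\cG$ percolates, in the sense that infinitely many points can
be reached from some black point. Then $\Prb(B(0,K)\to\infty)\to1$ as $K\to\infty$. We will show that a path entering a
large unexplored region can be steered to any part of it. The plan of this section and the next is that of Kozma and
Nitzan~\cite{KN}, which builds on Grimmett and Marstrand~\cite{GM}.

A {\em geometry} $(\Omega,A,T)$ consists of a bounded connected open set $\Omega$, a compact set $A\subset\Omega$, and a
non-empty open set $T$ with closure in $\Omega$. We enlarge it by a factor $M\to\infty$. With probability tending to 1,
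there is {\em no large hole}, meaning that $M\Omega$ contains no red-free ball of radius $M^{1/4}$. In that case, under any
boundary condition, a witness which reaches a distance $\sqrt M$ inside $M\Omega$ has diameter at most $2M^{1/4}$.

\begin{lemma}\label{l:weak}
For $\eps>0$ and $K\ge d$, there is $\delta=\delta(\eps,K)>0$ with the following property. Let $(\Omega,A,T)$ be a geometry.
Suppose that there are open sets $A'$ and $\Omega'$, with $A\subset A'\subset\Omega'$ and $\overline{\Omega'}\subset\Omega$,
such that, for all large $M$ and all $x\in MA'$,
\begin{equation}\label{seed}
\Prb(B(x,K)\to MT\text{ in }M\Omega')\ge1-\eps/8.
\end{equation}
Then, for all large $M$ and all boundary conditions for $M\Omega$,
\begin{equation}\label{imp}
\Prb(S\to MA)\ge1-\delta\quad\Longrightarrow\quad\Prb(S\to MT)\ge1-\eps .
\end{equation}
\end{lemma}
\begin{proof}
With probability $1-o(1)$, the blocks uncovered in $\cF_0$ are all within $\sqrt M$ of the boundary of $M\Omega$. Condition
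on such an $\cF_0$, and suppose that $u=\Prb(S\nto MT\mid\cF_0)\ge\eps/2$.

For a tile $a$ with center $x\in MA'$, let $F_a$ be the event that $B(x,3K)$ is red-free, and let $p=\Prb(F_a)$. Let $\cA$
consist of those tiles $a$ for which $\Prb(S\nto MT\mid F_a)\ge u/2$. If $n$ of the excluded tiles have disjoint balls, then
their events $F_a$ are independent, and Bessel's inequality gives $npu^2/4\le1$. So the number of excluded tiles is bounded
independently of $M$.

Together, $F_a$ and the event in \eqref{seed} imply $E_a$. By Harris's inequality, the probability that the first holds and
the second fails is at most $p\eps/8$. So, for $a\in\cA$,
\[
\Prb(E_a\mid S\nto MT)\ge(pu/2-p\eps/8)/u\ge p/4.
\]
\Th{glue} now shows that $\E[2^{-N}\mid\cF_0]\ge\delta_1$, for some $\delta_1=\delta_1(\eps,K)>0$.

On the other hand, if $S\to MA$ and there is no large hole, then the path visits so many tiles in $MA'$ that $N\ge\sqrt M$.
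By Markov's inequality, the outcomes of $\cF_0$ under consideration have total probability at most $(\delta+o(1))/\delta_1$.
Taking $\delta=\eps\delta_1/4$ gives $\Prb(S\nto MT)\le\eps/2+\eps/4+o(1)$.
\end{proof}

\begin{lemma}\label{l:any}
For each geometry and each $\eps>0$, there is $\delta>0$ such that \eqref{imp} holds for all large $M$ and all boundary
conditions.
\end{lemma}
\begin{proof}
Cover the unit sphere by a fixed number $n$ of balls of radius $1/32$ centered on it. Unless there is a large hole, a path
from $B(0,K)$ to infinity visits one of the corresponding balls $B(y,L/16)$, $\|y\|=L$, and does so in $B(0,2L)$. These $n$
events have equal probabilities. By Harris's inequality, the probability that one of them fails is at most the $n^{\rm th}$
root of the probability that all fail. Thus
\begin{equation}\label{root}
\lim_{K\to\infty}\liminf_{L\to\infty}\inf_{\|y\|=L}\Prb\big(B(0,K)\to B(y,L/16)\text{ in }B(0,2L)\big)=1 .
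\end{equation}

Choose $s>0$ and points $x_0,\dots,x_l$ so that $B(x_0,s)\subset T$, the balls $B(x_j,s)$ cover $A$, each $B(x_j,11s)$ lies in
$\Omega$, and each $x_j$ with $j\ge1$ is within $s$ of an earlier point. Let $T_j=\bigcup_{i\le j}B(x_i,s)$. If $j\ge1$ and
$x$ is within $s$ of $T_j$, then $x$ is within $3s$ of some $x_i$ with $i<j$. So $T_{j-1}$ contains a ball of radius $s/4$
whose center is at a distance between $s/2$ and $7s/2$ from $x$.

By \eqref{root}, \Lm{weak} applies to $(\Omega,\overline{T_j},T_{j-1})$ for every $\eps$, with a suitable $K$. Composing the
resulting $l$ implications proves the lemma.
\end{proof}

The next lemma will remove the dependence of $\delta$ on the geometry.

\begin{lemma}\label{l:free}
Fix $K$ and a geometry. Let $S_x$ be either the set of black points in $B(x,K)$, or a black point added at $x$. As
$M\to\infty$, uniformly in $x\in MA$,
\[
\Prb(S_x\to\infty,\ S_x\nto MT\text{ in }M\Omega)\to0 .
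\]
\end{lemma}
\begin{proof}
By compactness, after shrinking $\Omega$ and $T$ slightly and translating, it is enough to consider $x=0\in\Omega$. We may
also assume that $T$ is a small ball whose closure misses $B(0,3s)\subset\Omega$, for some $s>0$. Since $d\ge2$, the set
$\Omega_1=\Omega\setminus\overline{B(0,s/2)}$ is connected. Let $A_1=\{y:s\le\|y\|\le2s\}$, and, given $\eps$, take $\delta$
from \Lm{any} for $(\Omega_1,A_1,T)$.

Condition on the configuration in $B(0,sM/2)$. By the martingale convergence theorem, the conditional probability of
$S_0\to\infty$ tends to the indicator of this event. If it occurs and there is no large hole, then $S_0\to MA_1$ in $M\Omega$.
So, on all of $\{S_0\to\infty\}$ but a set of probability $o(1)$, the conditional probability of $S_0\to MA_1$ in $M\Omega$ is
at least $1-\delta$. Whenever this is so, the conditional probability of $S_0\nto MT$ in $M\Omega$ is at most $\eps$.
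\end{proof}

\begin{lemma}\label{l:strong}
For each geometry, $\Prb(S\to MA,\ S\nto MT)\to0$ as $M\to\infty$, uniformly over the boundary conditions for $M\Omega$.
\end{lemma}
\begin{proof}
Fix $\eps>0$, and choose $K$ with $\Prb(B(0,K)\to\infty)>1-\eps/8$. By \Lm{free}, condition \eqref{seed} holds with this $K$
for every geometry. So \eqref{imp} holds for every geometry with the same $\delta=\delta(\eps,K)$. Choose $n$ with
$(1-\delta)^n<\eps$. Take connected open sets
\[
\Omega=\Omega_0\supset\Omega_0'\supset\Omega_1\supset\Omega_1'\supset\dots\supset\Omega_n\supset A\cup\overline T,
\]
each containing the closure of the next.

For $j<n$, let $\cE_j$ be the event that $S\to M\Omega'_j$ in the complement of $M\overline{\Omega_{j+1}}$. It is determined by
the configuration outside $M\Omega_{j+1}$. If $S\to MA$ and there is no large hole, then every $\cE_j$ occurs.

Reveal the configuration outside $M\Omega_j$ for $j=0,1,\dots,n-1$ in turn, and stop as soon as $\cE_j$ has conditional
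probability at least $1-\delta$. The probability that we never stop, and yet every $\cE_j$ occurs, is at most $(1-\delta)^n$.
If we stop at $j$, then \eqref{imp} for $(\Omega_j,\overline{\Omega'_j},T)$ shows that $S\nto MT$ has conditional probability
at most $\eps$. The probability in the lemma is therefore at most $2\eps+o(1)$.
\end{proof}

\subsection{Lattice percolation (\cite{GM},~\cite{KN})}

For fixed $M$, \Lm{strong} concerns only a bounded region, so its bound survives a small increase in $\lambda$. This is what we
need for a comparison with site percolation.

\begin{proof}[Proof of \Th{main}]
Suppose that $\cG$ percolates at $\lambda$. Add a black point $O$ at the origin, and write $\theta(\lambda)=\Prb(O\to\infty)>0$.
For $v\in\Z^2\times\{0\}^{d-2}$, let
\[
\Lambda_v=Mv+[-M/2,M/2]^d,\qquad C_v=B(Mv,M/4).
\]
Connections in a union of the boxes $\Lambda_v$ will mean connections in its interior.

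Fix a small $\eps>0$, and take $M$ so large that the following three statements hold.
\begin{itemize}
\item For adjacent $v$ and $w$, and any boundary condition for $\Lambda_v\cup\Lambda_w$, we have
$\Prb(S\to C_v,\ S\nto C_w)\le\eps^2$ (\Lm{strong}).
\item For $w$ adjacent to $0$, we have $\Prb(O\to\infty,\ O\nto C_w\text{ in }\Lambda_0\cup\Lambda_w)\le\eps^2$ (\Lm{free}).
\item Some event $\cE$, determined by $\Lambda_0$, differs from $\{O\to\infty\}$ with probability at most $\eps^2$.
\end{itemize}
Choose $\lambda'>\lambda$ so that the distributions of the red points in two boxes, at intensities $\lambda$ and $\lambda'$, are
within $\eps^2$ in total variation. From now on we work at $\lambda'$.

We reveal boxes one at a time, beginning with $\Lambda_0$. Suppose that $\Lambda_v$ has just been revealed, and let $\Sigma$ be
the union of the revealed boxes. Declare $v$ {\em occupied} if $O\to C_v$ in $\Sigma$, and, for each unrevealed neighbour $w$ of $v$,
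\begin{equation}\label{occ}
\Prb\big(O\to C_w\text{ in }\Sigma\cup\Lambda_w\bigm|\text{the configuration in }\Sigma\big)\ge1-\eps .
\end{equation}
Next, reveal the box of any unrevealed neighbour of an occupied site, and continue. Markov's inequality, applied on $\cE$, shows
that $0$ is occupied with probability at least $\theta(\lambda)-14\eps$.

Consider a later site $v$, given everything revealed before it. When its neighbour was declared occupied, \eqref{occ} held with
$v$ in place of $w$. The event appearing there does not depend on boxes revealed in the meantime. So the first requirement for $v$
fails with probability at most $\eps$.

For an unrevealed neighbour $w$ of $v$, use the boundary condition given by the earlier boxes, with source $O$, and with all other
locations outside $\Lambda_v\cup\Lambda_w$ red. The probability that $O\to C_v$ in $\Sigma$, but $O\nto C_w$ in
$\Sigma\cup\Lambda_w$, is at most $2\eps^2$. By Markov's inequality, the probability that the first requirement holds and
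\eqref{occ} fails is at most $2\eps$. Hence $v$ is occupied with conditional probability at least $1-9\eps$.

Thus, given that $0$ is occupied, the occupied set dominates the cluster of an open origin in independent site percolation on
$\Z^2$ with parameter $1-9\eps$. By the Peierls argument, this cluster is infinite with probability tending to 1 as $\eps\to0$.
For small $\eps$, it also contains any given site with probability at least $1/2$.

It follows that $\cG$ percolates in a slab at $\lambda'$, and so at $\lambda$. It also follows that
$\theta(\lambda')\to\theta(\lambda)$ as $\lambda'\downarrow\lambda$. The latter statement is trivial if $\theta(\lambda)=0$. Now
$\theta$ is the decreasing limit of the probabilities that $O$ reaches a point outside $B(0,n)$. Each of these is continuous in
$\lambda$, being a locally uniform limit of probabilities of events determined by bounded regions. So $\theta$ is upper
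semicontinuous and non-increasing, and hence is also continuous from the left. This proves (iii), and (i) for ${\bf X}\ne{\bf S}$.

Finally, let $\cG$ be $\vec G_{\rm sec}$ or its reverse. We have shown that $\inf_v\Prb(O\to C_v)>0$ at $\lambda'$. For a large
$L\ge M$, all the neighbours of $O$ lie in $B(0,L)$ with probability close to 1. So, without the added point, the probability of a
path from $B(0,L)$ to $B(Mv,L)$ is bounded below, uniformly in $v\ne0$. By symmetry, so is the probability of a path back.

By Harris's inequality, with probability bounded below, both paths exist and both $B(0,3L)$ and $B(Mv,3L)$ are red-free. In that
case the black points of $B(0,L)$ and $B(Mv,L)$ all lie in one strongly connected subgraph. By Fatou's lemma, this happens for
infinitely many $v$ with positive probability. Therefore ${\bf O}$ or ${\bf I}$ at $\lambda$ implies ${\bf S}$ at some
$\lambda'>\lambda$. Since ${\bf S}$ implies both ${\bf O}$ and ${\bf I}$, we obtain (ii). Since also
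$\theta_{{\bf S},d}\le\theta_{{\bf O},d}$, we obtain (i) for ${\bf X}={\bf S}$.
\end{proof}

\section{Concluding Remarks}

In every dimension, and for all five types of percolation, the proportion of nodes with an infinite component tends to zero as the
density of eavesdroppers approaches its threshold. The argument gives no rate for this convergence, and no new numerical bounds on
the thresholds. It also leaves open the continuity of $\theta_{{\bf S},d}$ strictly below $\lambda_{{\bf S},d}$.

It would be interesting to know whether \Th{main}(ii) holds for the directed $k$-nearest neighbour graph of~\cite{BB}. There the
points serve both as vertices and as obstacles, so there is no obvious environment given which \Lm{corr} applies.

\end{document}
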